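\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\eproof}{$\quad\Box$\par\medskip}
\newcommand{\pf}{\noindent{\it Proof. }}

\begin{document}
\title{Julia sets of Hausdorff dimension four for polynomial automorphisms of $\bC^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a polynomial automorphism of $\bC^2$ with nontrivial dynamics has a Julia set of Hausdorff dimension $4$ whenever it has a periodic point both of whose multipliers are roots of unity. An example is $(z,w)\mapsto(w,w^2-z)$. We deduce a two-dimensional version of Shishikura's theorem: a generic volume preserving automorphism either has a Julia set of dimension $4$, or else all its periodic points are saddles and this remains true under volume preserving perturbations.
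\end{abstract}

\section{Introduction}
Throughout, $g$ denotes a polynomial automorphism of $\bC^2$ with dynamical degree $d>1$. Its Jacobian $a=\det Dg$ is a nonzero constant, and $g$ is volume preserving if $|a|=1$. We write $K^+$ and $K^-$ for the sets of points whose forward, respectively backward, orbit is bounded. We put $K=K^+\cap K^-$, $J^\pm=\partial K^\pm$ and $J=J^+\cap J^-$. The compact set $J$ is the Julia set of $g$.

A basic problem is to decide how large a Julia set can be. In one variable, Shishikura \cite{Sh} proved that the Julia set of $z^2+c$ has Hausdorff dimension $2$ for a generic $c$ in the bifurcation locus. These parameters are obtained by repeatedly perturbing parabolic ones. The parabolic quadratic polynomials themselves have Julia sets of dimension less than $2$, see \cite{ADU}.

In $\bC^2$ there are two obstructions to full dimension, both found by Wolf. If $g$ is hyperbolic, then $\dim_H J^\pm<4$, although $\dim_H J^+$ can be arbitrarily close to $4$, see \cite{W1}. If $|a|\neq1$, then the upper box dimension of $K$ is less than $4$, see \cite[Theorem 5.2]{W2}. This leaves the volume preserving mappings which are not hyperbolic. For these $K$ may have interior, as noted in \cite{SW}. In that case $J$ separates $\bC^2$ and so $\dim_H J\geq3$. To our knowledge it was not known whether $\dim_H J=4$ can occur.

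We show that it does occur, and that it is the typical behavior in the presence of a neutral periodic point.

First, we treat individual mappings. We call a periodic point {\it parabolic} if both of its multipliers are roots of unity. This forces $|a|=1$.

\medskip\noindent
Theorem 6.1. {\it Suppose that $g$ has a parabolic periodic point $p$. Then every neighborhood of $p$ contains horseshoes of Hausdorff dimension arbitrarily close to $4$. In particular, $\dim_H J=\dim_H J^\pm=4$.}
\medskip

There is no nondegeneracy assumption, and in contrast to the one-dimensional situation no perturbation is needed. The theorem applies, for instance, to the quadratic mappings
\[
(z,w)\mapsto(w,w^2-z)\qquad\mbox{and}\qquad (z,w)\mapsto(w,w^2+z).
\]

Second, we consider parameter spaces. We fix the degrees of the H\'enon factors of $g$, and we let $\cB$ be the closure of the set of volume preserving mappings having a periodic point which is not a saddle. We prove in Theorem \ref{thgen} that $\dim_H J=4$ on a dense $G_\delta$ subset of $\cB$. Last, we deduce that in every degree there are volume decreasing mappings with $\dim_H J$ arbitrarily close to $4$. Thus the upper bound in \cite{W2} cannot be made uniform.

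The proof runs as follows. Near a parabolic point, an iterate of $g$ is very close to the time-one map of a complex Hamiltonian flow. Most orbits of energy about $\delta$ travel for a time at least $\delta^{-\kappa}$, and undergo a shear comparable to this time, before they leave along a separatrix. There the exponentially small splitting of the separatrices changes their energy, and they return. Because the level curves of the Hamiltonian have finite area near the singular point, a proportion at least $\delta^{2\epsilon}$ of the energies returns in a controlled way, with $\epsilon$ as small as we like. This loss is negligible compared with the shear, and so the dimension is nearly full.

Several ingredients have well-known predecessors. The combination of a shear with a small splitting is the classical separatrix map. Duarte \cite{Du} and Gorodetski \cite{Go} used it for real area preserving mappings close to a parabolic bifurcation, and Gorodetski obtained horseshoes in $\bR^2$ of dimension close to $2$. The splitting at a parabolic point of the quadratic H\'enon map was analyzed by Gelfreich and Sauzin \cite{GS}. Our invariant curves are parabolic curves in the sense of \cite{Ha}, and we show that they split by an argument of Ushiki \cite{Us}. The passage from a dense set of parameters to a generic one is as in \cite{Sh}. The main new points are a uniform twist estimate for an arbitrary degenerate isolated singularity (Proposition \ref{twist}), and its use to produce a two-dimensional supply of returning orbits (Section 5).

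Section 2 fixes the notation. Section 3 studies the Hamiltonian of a parabolic point, Section 4 the splitting of its separatrices, and Section 5 the orbits which connect them. The horseshoes are constructed in Section 6. Section 7 deals with generic mappings.

\section{Notation and Preliminaries}
By \cite{FM}, $g$ is conjugate to a composition $g_1\circ\dots\circ g_r$, where
\[
g_i(z,w)=(w,P_i(w)-a_iz),\qquad \deg P_i=d_i\geq2,\quad a_i\neq0 .
\]
Then $d=d_1\cdots d_r$ and $a=a_1\cdots a_r$. We denote by $\cH$ the space of these compositions with $d_1,\dots,d_r$ fixed, parametrized by their coefficients. The sets $K$ are compact and locally uniformly bounded over $\cH$, and each iterate of $g$ has finitely many fixed points, see \cite{FM,BS}. The multipliers of a point $p$ of period $n$ are the eigenvalues of $Dg^n(p)$. If one lies inside and one outside the unit circle, then $p$ is a saddle. Saddles belong to $J$.

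By a {\it horseshoe} of $g$ we mean a compact set $\Lambda$, together with a mapping $F$ near $\Lambda$ which is locally a positive iterate of $g$, such that the following holds. The set $\Lambda$ is a locally maximal hyperbolic set of $F$ with $\dim_\bC E^u=\dim_\bC E^s=1$, and $F|_\Lambda$ is conjugate to a full shift on finitely many symbols. Saddles are dense in $\Lambda$, so $\Lambda\subset J$. Since $F$ is conformal along $E^u$ and along $E^s$, we have
\begin{equation}\label{bowen}
\dim_H\Lambda=t^u+t^s ,
\end{equation}
where $t^{u/s}$ is the unique zero of the decreasing pressure function
\[
t\mapsto P\bigl(F|_\Lambda,\mp t\log\|DF|_{E^{u/s}}\|\bigr),
\]
see \cite[Section 22]{Pe}, and also \cite{VW}. A horseshoe persists under perturbations of $g$. Its dimension varies continuously, by (\ref{bowen}), structural stability and the continuity of the pressure. Hence
\[
\dim_{hyp}g=\sup\{\dim_H\Lambda:\ \Lambda\mbox{ is a horseshoe of }g\}
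\]
is a lower semicontinuous function on $\cH$, and $\dim_{hyp}g\leq\dim_H J$.

\begin{lemma}\label{lemdim}
Let $\Lambda$ be a horseshoe. Suppose that, for some continuous choice of norms, $\|DF\|\leq L_i$ and $\|(DF)^{-1}\|\leq L_i$ at all points whose zeroth symbol is $i$. If $s_0>0$ and $\sum_iL_i^{-s_0}>1$, then $\dim_H\Lambda>2s_0$.
\end{lemma}
\pf The pressure does not depend on the norms. Both pressure functions are at least $\log\sum_iL_i^{-s_0}>0$ at $t=s_0$. Now apply (\ref{bowen}). \eproof

We write $D(c,r)$ for an open disk in $\bC$. The notation $A\asymp B$ means that $|A/B|$ is bounded above and below by positive constants.

\section{The Hamiltonian of a parabolic point}
In this section we approximate the dynamics near a parabolic point by a Hamiltonian flow, and we show that this flow has a uniform twist.

In Sections 3 to 6 we assume that $g$ has a parabolic periodic point at the origin. We choose an iterate $f$ of $g$ such that $f(0)=0$ and $Df(0)$ is unipotent. Then $\det Df\equiv1$, so $f$ preserves $\omega=dz\wedge dw$. The Hamiltonian vector field $X$ of a function $H$ is defined by $\omega(X,\cdot)=dH$.

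\begin{lemma}
There is a formal power series $\hat H$ with $\hat H(0)=0$ whose Hamiltonian vector field has time-one map $f$. The origin is an isolated, degenerate critical point of $\hat H$.
\end{lemma}
\pf A unipotent germ is the time-one map of a formal vector field $\hat X$ with nilpotent linear part, see \cite[Section 3]{IY}. Each Taylor coefficient of $(\exp u\hat X)^*\omega$ is a polynomial in $u$, and it is constant on the integers. Thus $\hat X$ preserves $\omega$, and it is the Hamiltonian vector field of some $\hat H$.

The exponential series shows that the components of $f-{\rm id}$ lie in the ideal generated by the partial derivatives of $\hat H$. This ideal has finite codimension, because $0$ is an isolated fixed point of $f$. The critical point is degenerate because $D\hat X(0)$ is nilpotent. \eproof

Let $H$ be the Taylor polynomial of $\hat H$ of a large degree $N$. Let $X$ be its Hamiltonian vector field and $\Phi^u$ the flow of $X$. Then
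\begin{equation}\label{approx}
f^{\pm1}(p)=\Phi^{\pm1}(p)+O(|p|^N).
\end{equation}
Let $\varpi$ be the minimal sequence of blow-ups over $0$ after which the total transform of $\{H=0\}$ has normal crossings. For each exceptional curve $D_i$, let $m_i$ and $l_i-1$ be the orders of vanishing of $H$ and of $\omega$ along $D_i$. Put $k_i=m_i-l_i$. By finite determinacy \cite[Section 6]{AGV}, the germs $H$ for all large $N$ differ only by local holomorphic changes of coordinates. Hence these integers do not depend on $N$. There are two cases.

\medskip
{\it Case I: $H$ has multiplicity at least $3$.} Then $k_i\geq1$ for all $i$. Indeed, for the first blow-up $k_i$ is the multiplicity minus $2$. Each later center lies on the strict transform, with some multiplicity $e\geq1$. The new value is $k_i+e-1$ if the center lies only on $D_i$, and it is $k_i+k_j+e$ if the center is $D_i\cap D_j$.

{\it Case II: $H$ has multiplicity $2$.} Then $H=w^2+z^j$ with $j\geq3$ in suitable local coordinates. The strict transform meets only one exceptional curve. For this curve $(m_i,l_i)$ equals $(j,j/2+1)$ if $j$ is even and $(2j,j+2)$ if $j$ is odd. So here too $k_i\geq1$.
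\medskip

We now fix the constants. Let $s_0\in(0,2)$ be arbitrary and put
\begin{equation}\label{const}
b=1+\max_i m_i,\qquad \kappa=\frac1{2b},\qquad \epsilon=\frac{\kappa(2-s_0)}4 .
\end{equation}
These numbers do not depend on $N$. We fix $N\geq20/(\epsilon\kappa)$, large enough for the above, and we put $M=N/b-1$. Then
\[
2\epsilon<\kappa,\qquad M\geq b+4,\qquad \epsilon(M-2)>1 .
\]
From now on all constants may depend on $N$.

\begin{lemma}\label{lemend}
Consider a point where the strict transform of $\{H=0\}$ meets an exceptional curve with data $m,l,k$. There are coordinates $(x,y)$ centered at this point, and a holomorphic germ $\alpha$, such that
\[
H=x^my,\qquad \omega=dt\wedge dH,\qquad\mbox{where}\quad t=x^{-k}+\alpha(H)\log x .
\]
\end{lemma}
\pf Choose coordinates with $H=x^my$. Then $\omega=x^{-k-1}A\,dx\wedge dH$, where $A=\sum A_{ij}x^iy^j$ and $A_{00}\neq0$. Substitute $y=H/x^m$ and integrate term by term in $x$. This gives $\omega=dt\wedge dH$ with $t=x^{-k}\tilde A+\alpha(H)\log x$, where
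\[
\tilde A=\sum_{i\neq mj+k}\frac{A_{ij}x^iy^j}{i-mj-k},\qquad \alpha(E)=\sum_jA_{mj+k,j}E^j .
\]
We have $\tilde A(0)\neq0$. So the implicit function theorem provides a holomorphic solution $\psi$ of $e^{-k\psi}+x^k\alpha(H)\psi=\tilde A$. Replace $(x,y)$ by $(xe^\psi,ye^{-m\psi})$. \eproof

We call a small bidisk in these coordinates, with $\{x=0\}$ removed, an {\it end}, and we regard it as a subset of $\bC^2$. On an end we put $T=x^{-k}$. Along the flow, in complex time,
\begin{equation}\label{Tdot}
dT/du=1+O(1/|T|).
\end{equation}
A {\it gate} is an end together with a branch of $x=T^{-1/k}$ on the sector $|\arg T-\pi/2|<\pi$. There are finitely many gates, say $n_0$. In each gate we fix a branch of $\log x$, so that $t=T+O(\log|T|)$. For large $t_0$, the functions $t$ and $E=H$ are coordinates identifying a part of the gate with
\begin{equation}\label{gate}
\{(t,E):\ |t|>t_0,\ \ |\arg t-\pi/2|<7\pi/8,\ \ |E|<|t|^{-b}\}.
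\end{equation}
Here we use that $|y|=|E||T|^{m/k}$ is small on this set. In these coordinates $\omega=dt\wedge dE$ and $\Phi^u(t,E)=(t+u,E)$. The origin of $\bC^2$ corresponds to $t=\infty$. Thus an orbit moves away from the origin along the negative real axis, and it approaches the origin along the positive real axis.

\begin{lemma}\label{lemgate}
On the set (\ref{gate}) we have $f^{\pm1}(t,E)=(t\pm1,E)+O(|t|^{-M})$.
\end{lemma}
\pf On an end, $|\varpi(x,y)|=O(|x|)$ and $\|D\varpi^{-1}\|=O(|x|^{1-l})$. So the error in (\ref{approx}) is $O(|x|^{N+1-l})$ in the coordinates $(x,y)$. Since $dt=O(|x|^{-k-1})$, it is $O(|x|^{N-m})$ in the coordinates $(t,E)$. Finally, $(N-m)/k\geq M$. \eproof

We come to the twist estimate. We identify vector fields with $\bC^2$-valued functions.

\begin{proposition}\label{twist}
There are a ball $U$ centered at $0$, a constant $c_0>0$, a bounded smooth vector field $V$ on $U\setminus\{0\}$, and a function $\theta$, with the following properties.

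{\rm i)} We have $dH(V)=H$, and $dx(V)=O(|x|)$ on each end.

{\rm ii)} Along each real-time orbit segment in $U\setminus\{0\}$,
\[
D\Phi^u(V)=V+\Bigl(\int_0^u\theta\circ\Phi^v\,dv\Bigr)X .
\]

{\rm iii)} We have $\re\theta\geq c_0$ and $|\theta|\leq2$.
\end{proposition}
\pf Let a dot denote differentiation along the real flow. If $V$ is smooth and $dH(V)=H$, then $DX\cdot V-\dot V$ lies in $\ker dH=\bC X$. Write it as $\theta_VX$. The variational equation then gives ii) with $\theta=\theta_V$.

Suppose that $V$ is holomorphic. Then $\theta_VX=[V,X]$. Taking the Lie derivative of $\omega(X,\cdot)=dH$ along $V$, we obtain
\begin{equation}\label{div}
\theta_V=1-{\rm div}_\omega V .
\end{equation}

In Case II take $V=\frac1jz\partial_z+\frac12w\partial_w$. Then $\theta_V\to\frac12-\frac1j>0$ at the origin. The flow of $V$ preserves $\{H=0\}$. So $V$ lifts to the resolution and is tangent to the exceptional curves, which gives i).

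In Case I we patch local solutions. Suppose that $V=\sum\chi_jV_j$, where $dH(V_j)=H$ and the $\chi_j$ are smooth real functions with sum $1$. Writing $V_j-V_1=\beta_jX$, we find $\theta_V=\sum\chi_j\theta_{V_j}-\sum\dot\chi_j\beta_j$. Since $|\dot\chi_j|\leq2|\partial\chi_j(X)|$, it follows that
\begin{equation}\label{patch}
\Bigl|\theta_V-\sum\chi_j\theta_{V_j}\Bigr|\leq2\sum|\partial\chi_j(V_j-V_1)| .
\end{equation}
Cover the exceptional divisor by finitely many charts in which $H$ equals $x^m$, $x^my$ or $x^my^{m'}$. Here $\{x=0\}$ is exceptional, and in the third case so is $\{y=0\}$. We arrange that each double point of the total transform lies in the closure of only one chart.

In charts of the first two kinds we use $W=\frac1mx\partial_x$. By (\ref{div}), $\theta_W=k/m+O(|x|)$. In a chart of the third kind we also have $W'=\frac1{m'}y\partial_y$, with $\theta_{W'}=k'/m'+O(|y|)$. There we use
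\[
\chi W+(1-\chi)W',\qquad\mbox{where}\quad\chi=\frac{\log|x|}{\log|xy|}.
\]
As $xy\to0$, the quantities $\chi|x|$, $(1-\chi)|y|$ and $\partial\chi(W-W')$ all tend to $0$. By (\ref{patch}), the function $\theta$ of this field equals $\chi k/m+(1-\chi)k'/m'+o(1)$.

Now patch these fields by a smooth partition of unity on the resolution. The overlaps of the charts stay away from the double points. On an overlap, each of the local fields tends to $0$, as a vector field on the resolution, when we approach the exceptional divisor. Hence the right side of (\ref{patch}) tends to $0$. We conclude that the distance from $\theta_V(p)$ to the real interval $[\min k_i/m_i,1]$ tends to $0$ as $p\to0$. This proves iii) on a small ball. The field $V$ is bounded, and it equals $W$ on sufficiently small ends, which gives i). \eproof

We record two consequences of i). First, $|X|=|dH|\geq{\rm const}\cdot|H|$ on $U$. Second, $dT(V)=O(|T|)$ on each end, and in each gate
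\begin{equation}\label{Vgate}
X=\partial_t,\qquad V=E\partial_E+O(|t|)\,\partial_t .
\end{equation}

\section{Splitting of the separatrices}
Here we work in one gate. The flow preserves the energy $E$, but we show that $f$ changes it by an exponentially small and nonzero amount. Put
\[
S^\pm=\{t:\ \im t\pm\re t>t_1\},
\]
where $t_1$ is large. We enlarge $t_1$ whenever this is convenient.

\begin{lemma}\label{lemcurve}
There are holomorphic mappings $\Gamma^\pm(t)=(t,0)+O(|t|^{2-M})$ on $S^\pm$ such that $f^{\pm1}(\Gamma^\pm(t))=\Gamma^\pm(t\pm1)$.
\end{lemma}
\pf We construct $\Gamma^+$; for $\Gamma^-$ one uses $f^{-1}$. Write $f(t,E)=(t+1,E)+\mathcal{E}(t,E)$. By Lemma \ref{lemgate} and Cauchy's estimates, $\mathcal{E}=O(|t|^{-M})$ and $D\mathcal{E}=O(|t|^{b-M})$ for $t$ near $S^+$ and $|E|\leq|t|^{-b}/2$. We look for $\Gamma^+(t)=(t,0)+\psi(t)$ with
\[
\psi(t)=-\sum_{n\geq0}\mathcal{E}\bigl((t+n,0)+\psi(t+n)\bigr).
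\]
On $S^+$ we have $|t+n|\asymp|t|+n$. Since $M\geq b+4$, for large $t_1$ the right side defines a contraction of the set of holomorphic $\psi$ with $\sup|t|^{M-2}|\psi(t)|\leq1$. Its fixed point gives $\Gamma^+$. \eproof

After enlarging $t_1$, the mappings $\Gamma^\pm$ are injective immersions, and the two curves are given over $S^\pm$ by graphs $E=\varphi^\pm(t)=O(|t|^{2-M})$. Put $I^\pm=E-\varphi^\pm(t)$. The function $I^\pm\circ f^{\pm1}-I^\pm$ is $O(|t|^{2-M})$, and it vanishes where $I^\pm$ does. The maximum principle in the disk $|E|<|t|^{-b}$ therefore yields
\begin{equation}\label{Iinv}
I^\pm\circ f^{\pm1}=\bigl(1+O(|t|^{-2})\bigr)I^\pm\qquad\mbox{for } t\in S^\pm,\ |E|<|t|^{-b},
\end{equation}
where the factor is holomorphic.

\begin{proposition}\label{split}
There are $c\in\bC\setminus\{0\}$ and an integer $\nu\geq1$ such that
\[
\varphi^-(t)-\varphi^+(t)=c\,e^{2\pi i\nu t}(1+o(1))
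\]
as $\im t\to+\infty$ with $\re t$ bounded.
\end{proposition}
\pf The function $\Theta=I^+\circ\Gamma^-$ is holomorphic on a quadrant $\im t>|\re t|+{\rm const}$, and it tends to $0$ at infinity. By (\ref{Iinv}), $\Theta(t+1)=e^{\gamma(t)}\Theta(t)$, where $\gamma$ is holomorphic and $\gamma=O(|t|^{-2})$. For a large $t_2$ and $0<\re t<1$ put
\[
\Psi(t)=\int_{it_2}^{i\infty}\frac{\gamma(v)\,dv}{1-e^{2\pi i(v-t)}} .
\]
Shifting the contour, we continue $\Psi$ across the sides of this strip for large $\im t$. The residue theorem gives $\Psi(t+1)=\Psi(t)-\gamma(t)$. By dominated convergence, $\Psi(t)\to0$ as $\im t\to+\infty$ with $\re t$ bounded. Hence $\Theta e^\Psi$ has period $1$ and tends to $0$. Its Fourier expansion shows that either $\Theta\equiv0$ or $\Theta(t)\sim ce^{2\pi i\nu t}$ with $c\neq0$ and $\nu\geq1$. Since $\Theta(t)=(\varphi^--\varphi^+)(t+o(1))$, it remains to exclude $\Theta\equiv0$.

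We follow \cite{Us}. The functional equations extend $\Gamma^\pm$ to injective holomorphic immersions $\bC\to\bC^2$ with $\Gamma^\pm(\bC)\subset K^\pm$. Take two copies of $\bC$, and identify a point of the first with a point of the second whenever $\Gamma^+$ and $\Gamma^-$ define the same germ of a curve at these points. By the identity theorem the quotient $\Sigma$ is Hausdorff, so it is a Riemann surface.

If $\Theta\equiv0$, then $\Sigma$ is connected. Since it contains a copy of $\bC$, uniformization shows that it is $\bC$ or the sphere. It is not the sphere, because it has a nonconstant holomorphic mapping to $\bC^2$. Injective entire functions are surjective, so both copies of $\bC$ fill $\Sigma$. Hence $\Gamma^+(\bC)=\Gamma^-(\bC)\subset K$, which contradicts Liouville's theorem. \eproof

From now on $\delta>0$ is a small parameter, and
\[
R=\lceil\delta^{-\epsilon}\rceil .
\]
Constants do not depend on $\delta$, and $o(1)$ refers to $\delta\to0$. For each gate $G$ and each sign $\sigma=\pm1$ choose $t_*=t_*(G,\sigma)$ with
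\[
|\re t_*|\leq1,\qquad ce^{2\pi i\nu t_*}=2\sigma\delta .
\]
Then $\im t_*\asymp\log(1/\delta)$. We describe the passage through a gate by the normalized energies before and after it,
\[
\xi=\delta^{-1}H\circ f^{-R},\qquad \zeta=\delta^{-1}H\circ f^{R}.
\]

\begin{proposition}\label{box}
For small $\delta$ there is an open set $B(G,\sigma)$ in the gate $G$, on which $t=t_*+O(1)$, such that the following holds.

{\rm i)} The mapping $(\xi,\zeta)$ is a biholomorphism from $B(G,\sigma)$ onto $D(-\sigma,\frac12)\times D(\sigma,\frac12)$, and $\omega\asymp\delta\,d\xi\wedge d\zeta$.

{\rm ii)} The sets $f^{\pm R}(B(G,\sigma))$ lie in $G$, and $t\circ f^{\pm R}=\pm R+t_*+\ell^\pm(\xi,\zeta)$. Here, in the $C^1$ sense,
\[
\ell^\pm(\xi,\zeta)=\frac1{2\pi i\nu}\log\frac{\zeta-\xi}{2\sigma}+o(1).
\]
\end{proposition}
\pf Use the coordinates $v_1=t-t_*$ and $v_2=I^-/\delta$, and let $(v_1,v_2)$ range over a fixed bounded set. By Proposition \ref{split},
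\[
I^+/\delta=v_2+2\sigma e^{2\pi i\nu v_1}+o(1).
\]
We have $\sum_{n\geq0}|t\pm n|^{-2}=o(1)$ and $\delta R^b=o(1)$. By induction on $n\leq R$, Lemma \ref{lemgate} and (\ref{Iinv}) show that the iterates under $f^{\pm n}$ stay in the region where (\ref{Iinv}) holds, and that
\[
t\circ f^{\pm n}=t\pm n+o(1),\qquad I^\pm\circ f^{\pm n}=(1+o(1))I^\pm .
\]
For $n=R$ we have $\varphi^\pm=O(R^{2-M})=o(\delta)$. Hence $(\xi,\zeta)$, as a function of $(v_1,v_2)$, converges locally uniformly to
\[
(v_1,v_2)\mapsto(v_2,\ v_2+2\sigma e^{2\pi i\nu v_1}).
\]
The limit has an inverse branch on $D(-\sigma,\frac34)\times D(\sigma,\frac34)$, given by the principal logarithm. Such a branch persists on the smaller bidisk, and it converges there together with its derivatives. Since $\omega=\delta\,dv_1\wedge dv_2$, both assertions follow. \eproof

\section{Connections between the gates}
We now study the long orbits which lead from one gate to the next. We first find such orbits for the flow. Then we move their endpoints to prescribed positions, and finally we compare the flow with $f$. Put
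\[
\eta=\frac1{12n_0},\qquad Z=\{p\in U:\ \delta/3\leq|H(p)|\leq3\delta\}.
\]
Let $\rho=|T|$ on the ends and $\rho=\infty$ elsewhere. We take $U$ so small that it does not meet the outer boundaries $|x|={\rm const}$ of the ends. On $Z\cap\{\rho\leq2\delta^{-\kappa}\}$ we have $|E|<|T|^{-b}/2$ and $y=o(1)$. In particular $\rho$ is smooth near this set. Moreover,
\begin{equation}\label{small}
p\in Z,\quad\rho(p)\geq\eta R\qquad\Longrightarrow\qquad|p|\leq R^{-\kappa}.
\end{equation}
Indeed, $|p|=O(\rho^{-1/k})$ on an end. Outside the ends, the monomial form of $H$ on the resolution gives $|p|=O(|H|^{1/b})$.

A {\it connection} from a gate $G$ to a gate $G'$ is a real-time orbit segment $\Phi^u(p)$, $0\leq u\leq\tau$, in $Z$, which starts at a point $(R+ih_0,E)$ of $G$ and ends at a point $(-R+ih_1,E)$ of $G'$, with $|h_0|,|h_1|\leq R$. We call $h_0,h_1$ its heights, $E$ its energy and $\tau$ its duration. Its {\it clearance} is
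\[
\mu=\min\Bigl\{(1-\eta)R,\ \min_{0\leq u\leq\tau}\rho(\Phi^u(p))\Bigr\}.
\]
For $0\leq u\leq\delta^{-\kappa}$ the orbit simply moves to the right in $G$. Consequently
\begin{equation}\label{long}
\tau\geq\delta^{-\kappa},\qquad\mbox{and so}\quad R^2/\tau=o(1).
\end{equation}

\begin{lemma}\label{lemexist}
Let $G$ be a gate and let $\delta/2\leq|E|\leq2\delta$. There is a connection starting in $G$, with energy $E$, such that
\[
\tau\leq\delta^{-2},\qquad|h_0|,|h_1|\leq(1-3\eta)R,\qquad\mu=(1-\eta)R .
\]
\end{lemma}
\pf For $|h|\leq R/2$ let $p_h$ be the point $(R+ih,E)$ of $G$. Let $\tau(h)\leq\infty$ be the first positive time at which its orbit meets the set $\{\re t=-R,\ |\im t|\leq R\}$ of some gate.

We claim that $\rho>(1-\eta)R$ up to this time. Otherwise consider the first time at which $\rho=(1-\eta)R$. This time exceeds $\delta^{-\kappa}>2R$. At this moment $|T|$ is not increasing, so $\re T\leq O(1)$ by (\ref{Tdot}). Follow the orbit backwards for a time at most $2R$. By (\ref{Tdot}), $T$ moves to the left, and $\im T$ changes by $O(1)$. Since $t=T+O(\log R)$, the orbit crosses the line $\re t=-R$ of some gate at a height of modulus at most $(1-\eta)R+O(\log R)<R$. This contradicts the definition of $\tau(h)$, and the claim follows. By (\ref{small}) the orbit stays in $U$ up to time $\tau(h)$.

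Next, the segments $\{\Phi^u(p_h):0\leq u\leq\tau(h)\}$ are embedded and pairwise disjoint. If not, one of them passes through some $p_{h'}$ at a positive time. This time exceeds $\delta^{-\kappa}$. Then the segment also passes through the point $(R/2+ih',E)$ of $G$, which contradicts the claim.

Equip the curve $\{H=E\}\cap U$ with the flat metric $|dp|/|X|$. Its Euclidean area is bounded, because $H$ is a fixed polynomial, and $|X|\geq{\rm const}\cdot\delta$ on it. So its flat area is $O(\delta^{-2})$. The mapping $(u,h)\mapsto\Phi^u(p_h)$ is a local isometry. Hence $\int\tau(h)\,dh=O(\delta^{-2})$, and the set where $\tau(h)>\delta^{-2}$ has length $O(1)$.

The mapping which sends $h$ to the terminal gate and height is injective, and it is piecewise a translation, with countably many pieces. Therefore the set of $h$ for which $|h_1|>(1-3\eta)R$ has length at most $6\eta Rn_0=R/2$. The parameter $h$ ranges over an interval of length $R$. So some $h$ avoids both exceptional sets. \eproof

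Consider a connection with $\mu\geq\eta R$. The mapping $\Phi^\tau$ preserves $E$ and commutes with the flow. Near the initial point it therefore has the form
\begin{equation}\label{period}
(t,E)\mapsto(t+\tau-\Pi(E),E)
\end{equation}
in the coordinates of $G$ and $G'$, where $\Pi$ is holomorphic. At the energy of the connection,
\begin{equation}\label{value}
\Pi(E)=\tau+2R+i(h_0-h_1).
\end{equation}
Apply the derivative of (\ref{period}) to $E\partial_E$. By (\ref{Vgate}) and Proposition \ref{twist},
\begin{equation}\label{shear}
-E\Pi'(E)=\int_0^\tau\theta+O(R),
\end{equation}
where $\theta$ is integrated along the connection. Together with (\ref{long}) this gives
\begin{equation}\label{shear2}
\re(-E\Pi'(E))\geq c_0\tau/2,\qquad|E\Pi'(E)|\leq3\tau .
\end{equation}
As long as the heights stay below $R$ in modulus, each nearby pair $(h_0,E)$ determines a nearby connection, whose $\tau$ and $h_1$ are given by (\ref{value}).

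\begin{lemma}\label{lemvar}
Consider a $C^1$ family of connections with $\mu\geq\eta R$, depending on a real parameter $s$. Let a dot now denote $d/ds$, and put $\lambda=\dot E/E$. Then $|\dot\tau|\leq3|\lambda|\tau$. The clearance is locally Lipschitz in $s$, and almost everywhere
\[
|\dot\mu|\leq(1+o(1))\max_{0\leq u\leq\tau}\Bigl|\dot h_0+\im\Bigl(\lambda\int_0^u\theta\Bigr)\Bigr|+O(|\lambda|R).
\]
\end{lemma}
\pf The first estimate follows from (\ref{value}) and (\ref{shear2}). The initial point has velocity $i\dot h_0X+\lambda E\partial_E$. By (\ref{Vgate}) and Proposition \ref{twist}, the point at time $u$ has velocity
\[
\lambda V+\beta X,\qquad\mbox{where}\quad\beta=i\dot h_0+\lambda\Bigl(\int_0^u\theta+O(R)\Bigr).
\]
It suffices to estimate the derivative of $\rho$ in this direction at a time $u$ where $\rho$ attains its minimum, assuming that this minimum is at most $(1-\eta)R$. Such a time is not an endpoint, since $\rho\geq R-O(\log R)$ at the endpoints. Hence $d\rho(X)=0$ there, and $\re\beta$ does not contribute. Moreover $|d\rho(iX)|\leq1+o(1)$ by (\ref{Tdot}), and $d\rho(\lambda V)=O(|\lambda|R)$. \eproof

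\begin{proposition}\label{conn}
Let $G$ be a gate, $\sigma=\pm1$, and $\delta/2\leq|E_0|\leq2\delta$. There are a gate $G'$ and a connection from $G$ to $G'$ with heights
\[
h_0^*=\im t_*(G,\sigma),\qquad h_1^*=\im t_*(G',-\sigma),
\]
whose duration $\tau$ and energy $E_*$ satisfy
\[
\delta^{-\kappa}\leq\tau\leq2\delta^{-2},\qquad|E_*-E_0|=O(R\delta/\tau).
\]
Moreover, let $n$ be an integer with $|n-\tau|\leq1$. On the bidisk
\[
\Delta=\bigl\{|t-R-ih_0^*|<\sqrt R,\ \ |E-E_*|<\sqrt R\,\delta/\tau\bigr\}
\]
of $G$, the function $\Pi$ is holomorphic and $E\Pi'(E)\asymp\tau$. In the coordinates of $G$ and $G'$ we have on $\Delta$
\begin{equation}\label{fn}
f^n(t,E)=(t+n-\Pi(E),E)+O(\delta^{10}).
\end{equation}
\end{proposition}
\pf Start with a connection of energy $E_0$ given by Lemma \ref{lemexist}, and let $G'$ be its terminal gate. We deform it, for $0\leq s\leq1$, so that both heights move at constant speed to $h_0^*$ and $h_1^*$. Thus
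\[
|\dot h_0|,\ |\dot h_1|\leq(1-3\eta)R+o(R).
\]
We let the energy rotate, $E=E_0e^{i\phi(s)}$ with $\phi$ real. By (\ref{value}) we have to solve the differential equation
\[
\dot\phi\cdot\re(-E\Pi'(E))=\dot h_1-\dot h_0 .
\]
While $\mu\geq\eta R$, we have $\dot\phi=O(R/\tau)$ by (\ref{shear2}), and hence $\dot\tau=O(R)$.

Since $\re\theta>0$, the function
\[
u\mapsto\dot h_0+\dot\phi\int_0^u\re\theta
\]
is monotone. By (\ref{shear}) and (\ref{long}), its values at $u=0$ and $u=\tau$ are $\dot h_0$ and $\dot h_1+o(1)$. Lemma \ref{lemvar}, with $\lambda=i\dot\phi$, now gives $|\dot\mu|\leq(1-3\eta)R+o(R)$. Consequently $\mu\geq2\eta R-o(R)$ throughout the deformation. The durations stay bounded, and by (\ref{small}) the orbits stay in a compact subset of $U\setminus\{0\}$. Therefore the deformation continues up to $s=1$. It yields the required connection, with $\mu\geq3\eta R/2$.

Let $\Delta'$ be the bidisk with the same center as $\Delta$ and twice the radii. Given $(t,E)\in\Delta'$, deform the pair $(h_0^*,E_*)$ to $(\im t,E)$ along a straight segment. Now $\dot h_0=O(\sqrt R)$ and $\lambda=O(\sqrt R/\tau)$. By Lemma \ref{lemvar} and (\ref{value}), the quantities $\mu$, $\tau$ and $h_1$ change only by $O(\sqrt R)$. So this deformation also continues to its end. In particular $\Pi$ continues analytically along every radius of the $E$-disk, and it is holomorphic there. By (\ref{shear2}), $E\Pi'\asymp\tau$.

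The orbit of $(t,E)$ up to time $n$ differs from the resulting connection only by pieces of duration $O(\sqrt R)$ inside the two gates. Hence it satisfies $\rho\geq\eta R$, and $\Phi^n(t,E)=(t+n-\Pi(E),E)$ on $\Delta'$.

It remains to compare $f^n$ with $\Phi^n$. For $0\leq j\leq n$ regard $\Phi^j$ as a mapping from $\Delta'$, with coordinates $(t,E)$, to $\bC^2$. Its derivative sends $\partial_t$ to $X$ and $\partial_E$ to $(V+O(\tau)X)/E$, and it has determinant $1$. So the derivative and its inverse both have norm $O(\delta^{-3})$. By (\ref{approx}) and (\ref{small}), for $q\in\Delta'$ and $j<n$,
\[
|f(\Phi^j(q))-\Phi^{j+1}(q)|=O(R^{-\kappa N})=O(\delta^{20}).
\]
It follows that $f(\Phi^j(q))=\Phi^{j+1}(q')$ with $|q'-q|=O(\delta^{17})$, provided that $q$ is at distance at least $\delta^{16}$ from the boundary of $\Delta'$. Both radii of $\Delta$ exceed $\delta^3$, and $n=O(\delta^{-2})$. By induction on $j$, for every $q\in\Delta$ we get $f^n(q)=\Phi^n(q'')$ with $|q''-q|=O(\delta^{15})$. Since $\Pi'=O(\delta^{-3})$, this proves (\ref{fn}). \eproof

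\section{Horseshoes and Julia sets of dimension four}
We now combine the passages of Section 4 with the connections of Section 5.

\begin{theorem}\label{thmain}
Suppose that $g$ has a parabolic periodic point $p$. Then every neighborhood of $p$ contains horseshoes of Hausdorff dimension arbitrarily close to $4$. In particular, $\dim_H J=\dim_H J^\pm=4$.
\end{theorem}
\pf We may assume that $p=0$. Let $s_0\in(0,2)$ be as in (\ref{const}). For all small $\delta$ we construct a horseshoe of dimension greater than $2s_0$ inside one of the boxes $B(G,\sigma)$. These boxes tend to $0$ as $\delta\to0$, so this proves the theorem.

\medskip
{\it Step 1: Choice of the connections.} Fix $(G,\sigma)$. Apply Proposition \ref{conn} with $E_0=\delta\zeta_0$ for each $\zeta_0$ in the closed disk $\overline D(\sigma,\frac18)$. For a suitable constant $C_1$, the resulting disks $D(E_*/\delta,C_1R/\tau)$ cover $\overline D(\sigma,\frac18)$.

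By compactness and the Vitali covering lemma, there are finitely many pairwise disjoint disks $D(\zeta_j,C_1R/\tau_j)$ among them whose threefold enlargements still cover. Comparing areas, we get $\sum\tau_j^{-2}\geq{\rm const}\cdot R^{-2}$. At the cost of a factor $n_0$, we keep only connections with one common terminal gate $G'$. Now (\ref{long}) and (\ref{const}) give
\begin{equation}\label{sum}
\sum_j\tau_j^{-s_0}\ \geq\ \delta^{-\kappa(2-s_0)}\sum_j\tau_j^{-2}\ \geq\ {\rm const}\cdot\delta^{-2\epsilon}.
\end{equation}

\medskip
{\it Step 2: The branches.} Write $B=B(G,\sigma)$ and $B'=B(G',-\sigma)$, and mark the objects belonging to $B'$ by a prime. For each $j$ choose an integer $n_j$ with $|n_j-\tau_j|\leq1$, and put $F_j=f^{n_j+2R}$.

Consider the points $(\xi,\zeta)\in B$ for which $v=\tau_j(\zeta-\zeta_j)$ lies in a fixed bounded set. By Proposition \ref{box}, $f^R$ maps them into the bidisk $\Delta$ of the $j$-th connection. We have $F_j(\xi,\zeta)=(\xi',\zeta')\in B'$ if and only if $f^{n_j+R}(\xi,\zeta)=f^{-R}(\xi',\zeta')$. By (\ref{fn}) this means that
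\begin{align}
\xi'&=\zeta+O(\delta^9),\label{e1}\\
{\ell'}^{-}(\xi',\zeta')&=\ell^+(\xi,\zeta)+Q_j(\zeta)+O(\delta^{10}).\label{e2}
\end{align}
Here the error terms are holomorphic functions of $(\xi,\zeta)$, and
\[
Q_j(\zeta)=2R+t_*-t_*'+n_j-\Pi_j(\delta\zeta).
\]
By (\ref{value}) and our choice of the heights, $|Q_j(\zeta_j)|\leq3$. Also $dQ_j/dv\asymp1$ on the disk $|v|<\sqrt R$. Cauchy's estimates therefore show that, for bounded $v$,
\[
Q_j=Q_j(\zeta_j)+L_jv+o(1)\qquad\mbox{with}\quad L_j\asymp1 .
\]

Prescribe $\xi$ and $\zeta'$ in $D(-\sigma,\frac12)$, and substitute (\ref{e1}) into (\ref{e2}). The functions $\ell^+$ and ${\ell'}^{-}$ are bounded. So for a large constant $C_2$, Rouch\'e's theorem gives exactly one solution with $|v|<C_2$. Thus on a vertical strip in $B$ the mapping $F_j$ is described by a holomorphic mapping
\begin{equation}\label{cross}
(\xi',\zeta)=Y_j(\xi,\zeta'),\qquad Y_j:\ D(-\sigma,\tfrac12)^2\to D(\zeta_j,2C_2/\tau_j)^2 .
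\end{equation}
Since $R\to\infty$, the disks $D(\zeta_j,2C_2/\tau_j)$ have pairwise disjoint closures. They are contained in $D(\sigma,\frac15)$. By Cauchy's estimates, $\|DY_j\|=o(1)$ on $D(-\sigma,\frac14)^2$.

Now differentiate (\ref{e1}) and (\ref{e2}) at the corresponding points. The derivatives of the error terms are $O(\delta^9\tau_j)=o(1)$, and $\partial{\ell'}^{-}/\partial\zeta'\asymp1$. Hence $\|DF_j\|=O(\tau_j)$ in the coordinates of the boxes. Since $F_j$ preserves $\omega$, Proposition \ref{box} shows that $\det DF_j\asymp1$ in these coordinates. So there is a constant $C_3$ with
\begin{equation}\label{lip}
\|DF_j\|\leq C_3\tau_j,\qquad\|(DF_j)^{-1}\|\leq C_3\tau_j .
\end{equation}

\medskip
{\it Step 3: The horseshoe.} Step 1 defines a self-map $(G,\sigma)\mapsto(G',-\sigma)$ of a set with $2n_0$ elements. Choose a cycle of this map, with boxes $B_0,\dots,B_{q-1},B_q=B_0$.

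Take a bi-infinite sequence $(j_i)$, where $j_i$ is one of the branches from $B_i$ to $B_{i+1}$, the indices of the boxes being read modulo $q$. By (\ref{cross}), the orbits with this itinerary are the solutions of
\[
(\xi_{i+1},\zeta_i)=Y_{j_i}(\xi_i,\zeta_{i+1}),\qquad i\in{\bf Z}.
\]
These equations define a contraction in the supremum norm, so there is exactly one solution. The disks in (\ref{cross}) are disjoint. Hence a point has at most one itinerary.

The estimate $\|DY_j\|=o(1)$ also shows that $DF_j$ preserves and expands the cone $|d\xi|\leq|d\zeta|$, and that its inverse preserves and expands the complementary cone. Therefore the points of $B_0$ which have a bi-infinite itinerary form a horseshoe $\Lambda$. Its mapping $F$ is the composition of $q$ consecutive branches, and its symbols are the tuples $(j_0,\dots,j_{q-1})$.

By (\ref{lip}), the derivative of $F$ and its inverse are bounded by $\prod_iC_3\tau_{j_i}$. By (\ref{sum}),
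\[
\sum_{(j_0,\dots,j_{q-1})}\ \prod_{i=0}^{q-1}(C_3\tau_{j_i})^{-s_0}\ \geq\ ({\rm const}\cdot\delta^{-2\epsilon})^q>1
\]
for small $\delta$. Lemma \ref{lemdim} gives $\dim_H\Lambda>2s_0$. \eproof

\noindent Remarks.\\
i) The set $J$ has empty interior, so its topological dimension is at most $3$. Hence the inequality $\dim_{top}J<\dim_H J$, which is proved in \cite{W2} for hyperbolic mappings, also holds for every mapping with a parabolic point.\\
ii) We used that $g$ is polynomial only in order to know that the fixed point is isolated and that $\Theta\not\equiv0$ in each gate. The construction applies to every holomorphic germ which preserves $\omega$, has unipotent derivative, and has these two properties.

\section{The generic case}
In this section we let $g$ vary in $\cH$. Let $\cV\subset\cH$ be either the set of all volume preserving mappings, or the set of mappings whose Jacobian equals a fixed root of unity. Let $\cB\subset\cV$ be the closure of the set of $g\in\cV$ which have a periodic point that is not a saddle. Both multipliers of such a point have modulus $1$.

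The following argument, which continues a periodic point to a mapping having only saddles, is in the spirit of \cite{BHI}.

\begin{lemma}\label{lemdense}
The mappings with a parabolic periodic point are dense in $\cB$.
\end{lemma}
\pf Let $g_0\in\cV$ have a point $p_0$ of period $n$ with multipliers $\lambda_1,\lambda_2$ of modulus $1$. Let $a_0$ be the Jacobian of $g_0$, and put
\[
\mathcal{P}=\{(g,p)\in\cH\times\bC^2:\ g^n(p)=p\}.
\]
This analytic set is defined by two equations, and its projection to $\cH$ is proper with finite fibers. So it has pure dimension $\dim\cH$. The slice $\cH_0=\{a=a_0\}$ is a connected manifold. For the same reasons, every irreducible component of $\mathcal{P}\cap\{a=a_0\}$ has dimension $\dim\cH_0$ and projects onto $\cH_0$.

The slice $\cH_0$ contains mappings all of whose periodic points are saddles. To see this, fix the $a_i$ and take $P_i(w)=L(w^{d_i}-1)$ with $L$ large. A bounded orbit corresponds to a bounded sequence with $w_{j+1}+a_iw_{j-1}=P_i(w_j)$, where $i$ depends periodically on $j$. Considering $\sup|w_j|$, we find $|w_j|\leq2$, and then $w_j^{d_i}=1+O(1/L)$. Thus $|P_i'(w_j)|\geq L$, and the cone criterion shows that the orbit is of saddle type.

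On $\{a=a_0\}$ the multipliers are determined by the trace of $Dg^n(p)$. It follows that the trace is nonconstant on each component of $\mathcal{P}\cap\{a=a_0\}$ through $(g_0,p_0)$. Hence the fiber of the mapping
\[
\mathcal{P}\to\bC^2,\qquad(g,p)\mapsto\bigl(a,\ {\rm tr}\,Dg^n(p)\bigr)
\]
has codimension $2$ at $(g_0,p_0)$. By Remmert's open mapping theorem, this mapping is open near $(g_0,p_0)$.

Choose roots of unity $\lambda_1',\lambda_2'$ close to $\lambda_1,\lambda_2$, and choose $a'$ close to $a_0$ with $(a')^n=\lambda_1'\lambda_2'$. If $a_0$ is a root of unity, we can do this with $a'=a_0$. The value $(a',\lambda_1'+\lambda_2')$ is attained at some $(g,p)$ close to $(g_0,p_0)$. Then $g\in\cV$, and $p$ is parabolic. \eproof

\begin{theorem}\label{thgen}
There is a dense $G_\delta$ subset of $\cB$ on which $\dim_H J=\dim_{hyp}g=4$. Consequently, a generic $g\in\cV$ has one of the following two properties.

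{\rm i)} All periodic points of all mappings in $\cV$ close to $g$ are saddles.

{\rm ii)} $\dim_H J=4$.
\end{theorem}
\pf Since $\dim_{hyp}$ is lower semicontinuous, the set
\[
\{g\in\cB:\ \dim_{hyp}g=4\}=\bigcap_{n\geq1}\{g\in\cB:\ \dim_{hyp}g>4-1/n\}
\]
is a $G_\delta$ set. It is dense in $\cB$ by Lemma \ref{lemdense} and Theorem \ref{thmain}. Its union with the open set $\cV\setminus\cB$ is a dense $G_\delta$ subset of $\cV$. \eproof

\begin{corollary}
For every choice of $d_1,\dots,d_r$, the maximum of $\dim_H J$ over $\cH$ equals $4$. The supremum over the mappings with $|a|<1$ also equals $4$, but it is not attained.
\end{corollary}
\pf Take $g_i(z,w)=(w,w^{d_i}-z)$. Then $Dg(0)^4={\rm id}$, so $\dim_{hyp}g=4$ by Theorem \ref{thmain}. By lower semicontinuity, $\dim_H J$ tends to $4$ along every sequence of volume decreasing mappings converging to $g$. The last assertion is \cite[Theorem 5.2]{W2}. \eproof

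\noindent Remarks.\\
i) Consider the area preserving H\'enon family $(z,w)\mapsto(w,w^2+c-z)$. For $c=2\cos\vartheta-\cos^2\vartheta$ it has a fixed point with multipliers $e^{\pm i\vartheta}$. Hence its complex Julia set has dimension $4$ whenever $\vartheta$ is a rational multiple of $\pi$. By the proof of Theorem \ref{thgen}, the same is true for a dense $G_\delta$ set of real parameters $c\in[-3,1]$.\\
ii) Our method does not decide whether these Julia sets have positive Lebesgue measure.

\end{document}
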